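\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title[Blow-up for defocusing Hartree equation]{Finite time blow-up for
defocusing Hartree equation with Riesz potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing Hartree equation on $\R^n$ with interaction
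$|x|^{-\g}$ has smooth, compactly supported data which blow up in finite
time, whenever $C_0\sqrt n\le\g<n$. In large dimension, this is all but a
vanishing proportion of the energy-supercritical range. The singularity is
self-similar. The main point is that the Hartree potential acts as a wall,
and that the profile is a scattering resonance of this wall. Unlike for a
local nonlinearity, the profile equation cannot be solved by shooting. No
computer assistance is used.
\end{abstract}
\maketitle

\section{Introduction}

We study the formation of singularities for the defocusing Hartree equation
\begin{equation}\label{eq:H}
 i\partial_tu+\Delta u=\left(|x|^{-\g}*|u|^2\right)u,\qquad 0<\g<n,\quad x\in\R^n.
\end{equation}
It is invariant under $u\mapsto b^{\sigma}u(b^2t,bx)$, and this scaling
preserves the $\dot H^{s_c}$ norm, where
\[
 s_c=\frac\g2-1,\qquad \sigma=\frac n2-s_c>1 .
\]
The conserved energy is positive. Finite energy solutions are global if
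$\g<4$ \cite{GV}; for the critical case $\g=4$, see \cite{MXZ1,MXZ2}. For
$\g>4$, the energy does not control the critical norm, and the question is
whether smooth localized solutions remain smooth.

For the local nonlinearity $|u|^{p-1}u$, this question was raised by
J.~Bourgain \cite{Bourgain}. T.~Tao \cite{Tao} obtained blow-up for a forced
system. The first counterexamples for the scalar equation are due to
F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS}, and rest on
imploding solutions to the compressible Euler equations (see also
\cite{CGSS}). More recently, self-similar blow-up was found in \cite{BCGS} for
$(n,p)=(3,27),(4,9),(5,7)$, and in \cite{OAI} for $n=12$ and large $p$. In
both papers, the profile solves an \emph{ordinary} differential equation, and
the matching of its two ends is certified by computer.

The situation is different for \eqref{eq:H}. There is no local pressure law,
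and for a general $\g$ the profile equation is \emph{nonlocal}. Moreover, if
$\g\le n-2$, the potential created by a radial density is radially
nonincreasing, so the force points away from the origin at all times. We have
found no blow-up result for \eqref{eq:H} in the literature, for any $(n,\g)$.

\begin{theorem}\label{thm:profile}
There exists an absolute constant $C_0\ge2$ such that the following holds. If
\begin{equation}\label{eq:range}
 C_0\sqrt n\le\g<n,
\end{equation}
then there are $a>0$, $\omega\in\R$ and a radial function
$Q\in C^\infty(\R^n;\C)$ such that
\begin{equation}\label{eq:profile}
 \Delta Q+ia(\sigma+y\cdot\nabla)Q+\omega Q=\left(|y|^{-\g}*|Q|^2\right)Q .
\end{equation}
Moreover, $|\partial^\alpha Q(y)|\lesssim\langle y\rangle^{-\sigma-|\alpha|}$
for all $\alpha$, and $|Q(y)|\gtrsim|y|^{-\sigma}$ for large $|y|$.
\end{theorem}

The profile has infinite mass and energy, but it can be localized.

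\begin{theorem}\label{thm:blowup}
Let \eqref{eq:range} be satisfied. There exist a radial function
$u_0\in C_0^\infty(\R^n)$ and $T,\kappa_*>0$ such that the solution to
\eqref{eq:H} with $u_{|t=0}=u_0$ belongs to $C([0,T);H^j)$ for all $j$ and
satisfies, with $L=\sqrt{2a(T-t)}$,
\begin{equation}\label{eq:conv}
 \left\|L^{\sigma-i\omega/a}u(t,L\,\cdot)-Q\right\|_{L^\infty}\le CL^{\kappa_*},
 \qquad 0\le t<T.
\end{equation}
In particular, $\|u(t)\|_{L^\infty}\sim\|Q\|_{L^\infty}L^{-\sigma}\to\infty$ as
$t\to T$.
\end{theorem}

\begin{corollary}\label{cor:crit}
The above solution satisfies
$\|u(t)\|_{\dot H^{s_c}}\gtrsim|\log(T-t)|^{\sigma/n}$ as $t\to T$. If
$0\le s<s_c$, then $T$, $\|u_0\|_{H^s}$ and the energy can be taken
arbitrarily small.
\end{corollary}

\begin{remark}
The threshold in \eqref{eq:range} is uniform up to $\g=n$. In large dimension,
it covers the Riesz potentials $(-\Delta)^{-\alpha/2}$ of every order
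$0<\alpha\le n-C_0\sqrt n$. The constant $C_0$ is obtained by compactness and
is not explicit. We prove nothing for $4<\g<C_0\sqrt n$. The restriction comes
from the parameter $\theta$ of \S\ref{sec:strategy}, which has to be small, and
is of order $n/\g^2$ when $\g\lesssim n^{2/3}$.
\end{remark}

Several ideas come from earlier works. The matching of a regular solution with
a nonoscillatory tail is the scheme of \cite{BCGS,OAI}. In \cite{OAI}, a large
power produces a core with a free exterior, and the matching is solved by a
degree argument; here the large parameter is the dimension. The Airy
resonances of a convex obstacle and their study by complex scaling are
classical \cite{HL,SZ}, and so are barrier top resonances \cite{BCD87}. The
localization follows \cite{MRRS,Li,BCGS}. In that step we use the smoothing
effect of the convolution to treat the Hartree term as a lower order one, as
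in \cite{CM}.

In \S\ref{sec:strategy}, we turn \eqref{eq:profile} into a fixed point problem
for the potential. The estimates on the associated linear equation are
gathered in \S\ref{sec:prelim}. We prove Theorem~\ref{thm:profile} in
\S\ref{sec:existence}, Theorem~\ref{thm:blowup} in \S\ref{sec:local}, and
Corollary~\ref{cor:crit} in \S\ref{sec:cor}.

\section{General strategy}\label{sec:strategy}

Set $\nu=n/2-1$ and $\mu=\g/2-2$, and seek $Q$ of the form
\begin{equation}\label{eq:QP}
 Q(y)=e^{-iar^2/4}r^{-\nu}P(s),\qquad r=|y|=e^s .
\end{equation}
With $E=\omega-ias_c$, Equation \eqref{eq:profile} becomes
\begin{equation}\label{eq:P}
 P''=qP,\qquad q=\nu^2-Ee^{2s}-\frac{a^2}4e^{4s}+r^2\left(|y|^{-\g}*|Q|^2\right).
\end{equation}
In polar coordinates, the last term is
\begin{equation}\label{eq:calW}
 \W(s)=e^{-\mu s}(\kappa*g)(s),\qquad g=e^{-\mu s}|P|^2,
\end{equation}
where
\[
 \kappa(s)=|\mathbb S^{n-2}|\int_0^\pi d_\varphi(s)^{-\g/2}\sin^{n-2}\varphi\,d\varphi,
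 \qquad d_\varphi(s)=2\cosh s-2\cos\varphi .
\]

Suppose that Theorem~\ref{thm:profile} is false. Then there is a sequence of
pairs $(n,\g)$, with $\g<n$ and $\g/\sqrt n\to\infty$, for which no profile
exists. Up to a subsequence,
$h:=\mu^{3/2}/(\sqrt2\nu)\to h_\infty\in[0,\infty]$. We shall construct a
profile for every pair far enough along this sequence. We distinguish three
cases, and define a length $\ell$ in each of them:
\[
 \text{(I)}\ h_\infty=\infty,\ \ \ell=(2\nu^2)^{-1/3};\qquad
 \text{(II)}\ 0<h_\infty<\infty,\ \ \ell=\frac1\mu;\qquad
 \text{(III)}\ h_\infty=0,\ \ \ell=\frac1\mu .
\]
Put
\[
 \eps=(2\nu^2\ell^3)^{-1/2},\qquad\theta=\nu\ell/\mu,\qquad\xi=s/\ell .
\]
Then $\eps=1$ in case I, and $\eps=h$ otherwise. In all cases, $\ell\to0$ and
$\theta\to0$. We view functions of $s$ also as functions of $\xi$.

We replace $(a,\omega)$ with a parameter $\lambda\in\Omega$, where $\Omega$ is
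a fixed closed disc in $\{\Re\lambda<0,\ \Im\lambda<0\}$, by setting
\begin{equation}\label{eq:param}
 a=-\frac{2\nu^2\ell}{s_c}\Im\lambda\asymp\nu\theta,\qquad
 E=\nu^2-\frac{a^2}4+2\nu^2\ell\lambda .
\end{equation}
We also replace the last term of $q$ with a given function $2\nu^2\ell W$. This
gives the linear equation
\begin{equation}\label{eq:lin}
 \eps^2P_{\xi\xi}=\left(W-F-\lambda e^{2s}\right)P,\qquad
 F=\frac{e^{2s}-1}{2\ell}\left(1+\frac{a^2}{4\nu^2}e^{2s}\right).
\end{equation}
Note that $F\to\xi$ locally uniformly. Equation \eqref{eq:lin} has a solution
$P_-$ which is regular at $r=0$, and an outgoing solution $P_+$, for which $Q$
has no quadratic phase at infinity. We need $(W,\lambda)$ such that $P_+$ and
$P_-$ are proportional, and $W$ is a positive multiple of $\W$. The multiple
is then absorbed in the amplitude of $P$.

The factor $e^{-\mu s}$ in \eqref{eq:calW} makes $W$ a wall of thickness
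$1/\mu$, and the free amplitude allows us to place this wall at $s=0$. In
case~I, the wall acts as a Dirichlet condition, and $\lambda$ is close to a
rotated zero of the Airy function. In the other cases, $W$ is close to an
exponential. In case~III, the resonance is created by a complex critical point
of $e^{-\xi}-\xi$. The two conditions are solved together, thanks to the
following lemma.

\begin{lemma}\label{lem:fixed}
Let $\K$ be a nonempty closed convex subset of a Fr\'echet space, and
$D\subset\C$ an open disc. Let $\T:\K\times\overline D\to\K$ and
$f:\K\times\overline D\to\C$ be continuous, with relatively compact ranges. Let
$f_0$ be holomorphic near $\overline D$, with a zero in $D$. If $|f-f_0|<|f_0|$
on $\K\times\partial D$, then $\T(W,\lambda)=W$ and $f(W,\lambda)=0$ for some
$(W,\lambda)\in\K\times D$.
\end{lemma}

\begin{proof}
Fix $W_0\in\K$. The compact homotopy
\[
 (W,\lambda)\mapsto\big(t\T+(1-t)W_0,\ \lambda-tf-(1-t)f_0\big),\qquad 0\le t\le1,
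\]
with values in $\K\times\C$, has no fixed point on $\K\times\partial D$. Its
fixed point index \cite{GD} is therefore constant. For $t=0$, it is the number
of zeros of $f_0$ in $D$, which is positive.
\end{proof}

It remains to specify the potentials. Let
$R=\theta^{-1}|\log\theta|^{1/2}$, $s_1=\log R\to\infty$, and
\[
 \Sigma=\left\{s\in\C;\ |\Im s|<\pi/8,\ |\arg(e^{2s}-R^2)|<\pi/4\right\}.
\]
Let $c_*=1$ in cases I and III. In case II, $c_*$ is given by
Lemma~\ref{lem:model}. We call a continuous function $W:\R\to[0,\infty)$
\emph{admissible} if:
\begin{itemize}
\item $e^{-2s}W$ is bounded on $\R_-$, and $W\le3c_*e^{-\mu s/4}$ on $[0,s_1]$;
\item $W_{|(s_1,\infty)}$ extends holomorphically to $\Sigma$, with
$|W|\le e^{-\mu s_1/4}$ there.
\end{itemize}
Until the end of \S\ref{sec:existence}, limits are taken along our sequence,
and all the estimates are uniform in $\lambda\in\Omega$ and in the admissible
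potential. The constants $C,c>0$ may depend on $h_\infty$ and $\Omega$, while
$C_n$ may also depend on $(n,\g)$.

\section{Preliminary estimates}\label{sec:prelim}

We start with the kernel. Let $\kappa_0=\int_0^{1/\mu}\kappa$, and let
$\kappa^\flat$ be the part of $\kappa$ coming from the angles
$\varphi\in[\pi/3,2\pi/3]$. Both $\kappa$ and $\kappa^\flat$ are even, locally
integrable, and decreasing on $(0,\infty)$. Denote
$\mathcal S=\{|\Im s|<1/2\}$.

\begin{lemma}\label{lem:kernel}
$(1)$ For $s,t\ge0$, $\kappa(s+t)\le2^\g e^{-\g t/2}\kappa(s)$. Hence
$\int_\R\kappa(t)e^{\mu|t|}dt\le C^\g\kappa_0$.\\
$(2)$ The function $\kappa$ extends holomorphically to $\{\Re s>0\}$, and
$|\kappa(s)|\le2^\g\kappa(\Re s)$ if $|\arg s|\le\pi/4$. The same holds for
$\kappa-\kappa^\flat$.\\
$(3)$ The function $\kappa^\flat$ is holomorphic in $\mathcal S$, where
$|\kappa^\flat(s)|\le e^{\g(\Im s)^2}\kappa^\flat(\Re s)$. For $s\in\C$ and
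$s'\in\R$ with $|s|,|s'|\le1/4$,
\[
 |\kappa^\flat(s-s')-\kappa^\flat(s')|\le
 \left(e^{C\g|s|(|s|+|s'|)}-1\right)\kappa^\flat(s').
\]
$(4)$ If $\g=o(n)$, then $\kappa-\kappa^\flat\le e^{-cn}\kappa$ on $\R$.
\end{lemma}

\begin{proof}
Write $d_\varphi(s)=4\sinh^2(s/2)+4\sin^2(\varphi/2)$. The addition formula
for $\sinh$ gives
\begin{equation}\label{eq:d}
 d_\varphi(s+t)\ge\cosh^2(t/2)\,d_\varphi(s),\qquad s,t\ge0,
\end{equation}
which is the first part of (1). The second part follows by summing over
intervals of length $1/\mu$, since $\g/2=\mu+2$.

The factorization $d_\varphi(s)=e^s(1-e^{-s+i\varphi})(1-e^{-s-i\varphi})$
defines the extension in (2), and shows that
$|d_\varphi(s+ib)|^2=d_{\varphi+b}(s)d_{\varphi-b}(s)$ for real $s,b$. If
$|b|\le s$, then
$d_\varphi(s)^{1/2}\le d_{\varphi\pm b}(s)^{1/2}+|b|\le2d_{\varphi\pm b}(s)^{1/2}$.
This proves (2).

If $|\cos\varphi|\le1/2$, then $d_\varphi(s)\ge\cosh s$ on $\R$. Thus
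$\Re d_\varphi(s+ib)\ge(1-b^2)d_\varphi(s)$, and
$|\partial_s\log d_\varphi|\le C|s|$ for complex $|s|\le1/2$. This proves (3).

Finally, $d_\varphi(s)\le4\cosh^2(s/2)$, while
$d_\varphi(s)\ge\cosh^2(s/2)\sin^2\varphi$ by \eqref{eq:d}. Hence
$\kappa-\kappa^\flat\le C\sqrt n\,2^\g(3/4)^{(n-2-\g)/2}\kappa$, which gives (4).
\end{proof}

We normalize the solutions $P_\pm$ below, by a positive factor, so that
\[
 v_\pm=(P_\pm,\eps\partial_\xi P_\pm)_{|s=0}
\]
is a unit vector of $\C^2$. A tilde refers to a second admissible potential
$\widetilde W$, with the same $\lambda$.

Since $q-\nu^2=O(e^{2s})$ at $-\infty$, a Volterra equation gives a solution
$P_-$ which is asymptotic there, with its derivative, to a positive multiple
of $e^{\nu s}$.

\begin{lemma}[Regular solution]\label{lem:left}
On $\R_-$, $|P_-|$ is nondecreasing, $\overline{P_-}P_-'$ has nonnegative real
and imaginary parts, and
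\begin{equation}\label{eq:left}
 |P_-(s)|\le\exp\left(\nu s+\tfrac\nu2(1-e^{2s})\right).
\end{equation}
Moreover, $|\det(v_-,\widetilde v_-)|\le C(\eps\ell)^{-1}\sup_{\R_-}|W-\widetilde W|$.
\end{lemma}

\begin{proof}
On $\R_-$ we have $\Im q>0$ and $\Re q\ge\nu^2(1-e^{2s})+2\nu^2\ell W\ge0$. The
identity
\begin{equation}\label{eq:green}
 \overline{P_-}P_-'(s)=\int_{-\infty}^s\left(|P_-'|^2+q|P_-|^2\right)
\end{equation}
gives the first two claims, and shows that $P_-$ does not vanish. We have
$|P_-|''\ge\nu^2(1-e^{2s})|P_-|$, and $\rho=\exp(\nu s-\nu e^{2s}/2)$ satisfies
the reverse inequality. Therefore $|P_-|/\rho$ is nondecreasing, hence
\eqref{eq:left}. The last claim follows from \eqref{eq:left} and
\begin{equation}\label{eq:wronsk}
 \partial_\xi\left[\eps(P\widetilde P_\xi-P_\xi\widetilde P)\right]
 =\eps^{-1}(\widetilde W-W)P\widetilde P .\qedhere
\end{equation}
\end{proof}

Set $z=ae^{2s}/2$, $z_1=aR^2/2$ and $\beta=\nu^2/a$. By \eqref{eq:param},
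$\beta\asymp\nu/\theta$ and $\beta/z_1\to0$. For a function on $\Sigma$, we
write $P^*(s)=\overline{P(\bar s)}$.

\begin{lemma}[Outgoing solution]\label{lem:right}
Equation \eqref{eq:lin} has a solution $P_+$ which extends holomorphically to
$\Sigma$, where $P_+'/P_+=iz(1+p)$ with $|p|\le2\beta/|z|$. It satisfies
\begin{gather}
 |P_+(s)|\le e^{C\mu\theta^2+\mu s/20}\ \text{ on }[0,s_1],\qquad
 |P_+(s_1)|\le e^{o(\mu s_1)},\label{eq:mid}\\
 |P_+P_+^*(s)|=|P_+(s_1)|^2\,e^{2\mu(\Re s-s_1)+o(\mu)}\ \text{ in }\Sigma,\label{eq:far}\\
 |\det(v_+,\widetilde v_+)|\le\frac1\eps\int_0^{s_1/\ell}|W-\widetilde W|
 |P_+\widetilde P_+|\,d\xi+e^{o(\mu s_1)}\sup_\Sigma|W-\widetilde W| .\label{eq:det}
\end{gather}
\end{lemma}

\begin{proof}
In the variable $z$, $\Sigma$ is the sector $|\arg(z-z_1)|<\pi/4$, and the
Riccati equation reads
\[
 \partial_zp+ip=G(z,p):=\frac1{2i}\left(p^2+\frac{\nu^2(1+2\ell W)}{z^2}
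 -\frac{2E}{az}\right)-\frac{1+p}z .
\]
We solve it in the form
\[
 p(z)=-\int_0^{\infty e^{i\pi/4}}e^{iw}\,G\big(z+w,p(z+w)\big)\,dw .
\]
The path stays in the sector, $|z+w|\ge|z|$ on it, and $\int|e^{iw}||dw|=\sqrt2$.
If $|p|\le2\beta/|z|$, then $|G|\le(1+o(1))\beta/|z|$ and $\partial_pG=o(1)$. So
the right hand side is a contraction, for the uniform norm, on the holomorphic
functions with $|p|\le2\beta/|z|$. This defines $P_+$ in $\Sigma$, and then on
$\R$ by \eqref{eq:lin}. We also get
\begin{equation}\label{eq:plip}
 \sup_\Sigma|p-\widetilde p|\le C\nu^2\ell z_1^{-2}\sup_\Sigma|W-\widetilde W| .
\end{equation}

Let $J=(P_+'P_+^*-P_+P_+^{*\prime})/(2i)=z(1+\psi)P_+P_+^*$, where
$\psi=(p+p^*)/2$. Since $W^*=W$ and $\Im E=-as_c$, we have $J'=2s_czP_+P_+^*$,
that is, $J'/J=2s_c/(1+\psi)$. Along the segment from $z_1$ to $z$,
$\int|\psi||ds|\le C\beta/z_1=o(1)$. As $s_c=\mu+1$, \eqref{eq:far} follows.

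On $[0,s_1]$, consider $\mathcal E=\eps^2|\partial_\xi P_+|^2+(1+F)|P_+|^2$. Then
$\mathcal E(0)=1$ and
\[
 \partial_\xi\mathcal E\le\left(\frac{Ce^{2s}}{\eps\sqrt{1+F}}
 +\frac{\partial_\xi F}{1+F}\right)\mathcal E .
\]
Since $F\ge(e^{2s}-1)/(2\ell)$, Gronwall's lemma yields
$|P_+|^2\le\mathcal E/(1+F)\le\exp(C\mu\theta\sqrt{e^{2s}-1})$. The quantity
$\theta\sqrt{e^{2s}-1}$ is at most $C\theta\sqrt s$ for $s\le1$, and at most
$\theta Rs/s_1=o(s)$ for $1\le s\le s_1$. This proves \eqref{eq:mid}. To get
\eqref{eq:det}, integrate \eqref{eq:wronsk} up to $s_1$, and use
\eqref{eq:plip} together with $\eps\nu^2\ell^2/z_1\le1$.
\end{proof}

To identify $P_+$ near $s=0$, we use its decay along a complex ray. Let
$\mathcal C=\{|\Im s|\le\min(\Re s,1/4)\}$.

\begin{lemma}\label{lem:ray}
Assume moreover that $W$ is holomorphic in $\mathcal S$, and $|W|\le C$ on
$\mathcal C$. Let $\xi_0\in\C$ be bounded. On the ray
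$\zeta=e^{2s}=e^{2\ell\xi_0}+2\ell te^{i\pi/8}$, $t\ge0$, the function
$Y=\zeta^{1/2}P_+$ solves $Y_{tt}=-AY$, where
\[
 \eps^2A=e^{i\pi/4}\zeta^{-2}\left(F+\lambda\zeta-W+\eps^2\ell^2\right),
\]
and
\begin{equation}\label{eq:flux}
 \Im(\overline YY_t)(t)=\int_t^\infty(\Im A)|Y|^2 .
\end{equation}
There is a constant $t_0$ such that $\eps^2\Im A\ge ct|\zeta|^{-2}$ for $t\ge t_0$.
\end{lemma}

\begin{proof}
The equation is a direct computation. The ray eventually lies in $\Sigma$,
where $\log P_+=iz/2+O(\log|z|)$ for fixed $(n,\g)$. So $Y$ and $Y_t$ decay
exponentially, and \eqref{eq:flux} follows.

We have $(\zeta-1)/(2\ell)=te^{i\pi/8}+O(1)$. For $t\ge t_0$ large, it follows
that $0\le\arg\zeta\le\arg(\zeta-1)\le3\pi/16$, and that $s\in\mathcal C$.
Therefore $e^{i\pi/4}(\zeta-1)\zeta^{-j}$ has its argument in
$[\pi/16,7\pi/16]$ for $j=1,2$, and
$\Im(e^{i\pi/4}\zeta^{-2}F)\ge ct|\zeta|^{-2}$. The other terms of $\eps^2A$ are
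$O(|\zeta|^{-1})$. They are absorbed, since $t/|\zeta|\ge c\min(t,1/\ell)$.
\end{proof}

Given $(W,\lambda)$, we now define $g$ and $\W$ by \eqref{eq:calW}, with
$P=P_-$ on $(-\infty,0)$ and $P=P_+$ on $[0,\infty)$. We split $g=g_0+g_\infty$,
with $g_0=g\mathbf 1_{s\le s_1}$, and $\W=\W_0+\W_\infty$ accordingly.

\begin{lemma}\label{lem:new}
The functions $\W_0$ and $\W_\infty$ extend holomorphically to $\Sigma$, and
\[
 |\W_0(s)|\le2^\g\W_0(\Re s)\ \text{ in }\Sigma,\qquad
 |\W_\infty|\le e^{-\mu s_1}\kappa_0\ \text{ on }\R\cup\Sigma .
\]
If $\g=o(n)$ and $\kappa$ is replaced with $\kappa-\kappa^\flat$ on the left hand
sides, these bounds hold with an extra factor $e^{-cn}$.
\end{lemma}

\begin{proof}
For $s\in\Sigma$, consider the path from $s_1$ to $s$ which is a segment in
the variable $z$. Along it, $|\arg ds'|\le\pi/4$. Hence
$|\arg(s-s')|\le\pi/4$ for $s'$ on this path, and also for $s'\le s_1$. The
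claim on $\W_0$ follows from Lemma~\ref{lem:kernel}(2).

By \eqref{eq:mid} and \eqref{eq:far}, $g=e^{-\mu s}P_+P_+^*$ satisfies
$|g(s)|\le e^{-(2-o(1))\mu s_1}e^{\mu\Re s}$ in $\Sigma$. The extension of
$\W_\infty$ is given by
\[
 e^{\mu s}\W_\infty(s)=\int_{s_1}^s\kappa(s-s')g(s')\,ds'+\int_0^\infty\kappa(t)g(s+t)\,dt,
\]
with the above path. Lemma~\ref{lem:kernel}(1)--(2) gives
$|\W_\infty|\le C^\g e^{-(2-o(1))\mu s_1}\kappa_0$ on $\R\cup\Sigma$, and
$C^\g=e^{o(\mu s_1)}$. For the last claim, use Lemma~\ref{lem:kernel}(4).
\end{proof}

\begin{remark}\label{rem:compact}
Fix $(n,\g)$, and endow the potentials with the topology of locally uniform
convergence on $\R$ and on $\Sigma$. By \eqref{eq:left}, \eqref{eq:mid} and
\eqref{eq:far}, the function $Q$ associated with $P$ satisfies
$|Q|\le C_n\langle y\rangle^{-\sigma}$. Since $2\sigma+\g>n$, the functions
$e^{-2s}\W=|y|^{-\g}*|Q|^2$ are uniformly bounded and equicontinuous on $\R^n$.
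By the theorems of Ascoli and Montel, the functions $\W$ form a relatively
compact set. On the set where $e^{-2s}W\le M$ on $\R_-$, the solutions $P_\pm$
depend continuously on $(W,\lambda)$, by dominated convergence in their
integral equations. So does $\W$, since it is determined by its values on
$\R$. The same holds for $\W^\flat=e^{-\mu s}\kappa^\flat*g$, with locally
uniform convergence in $\mathcal S$.

Below, we normalize $\W$ by a factor which is at most $C_n$. We can thus fix
$M=M(n,\g)$ so large that the bound $e^{-2s}W\le M$ on $\R_-$ is always
reproduced. We include this bound in the definition of the sets $\K$.
\end{remark}

\section{Existence result: proof of Theorem~\ref{thm:profile}}\label{sec:existence}

In each case, we construct a set $\K$, a map $\T$, and a function $f$ which
vanishes exactly when $v_+$ and $v_-$ are proportional. We then show that $f$
converges uniformly to a holomorphic function $f_0$ with an isolated zero, so
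that Lemma~\ref{lem:fixed} applies on a small disc. To prove uniform
convergence, it suffices to consider arbitrary sequences of potentials and of
parameters, and to extract subsequences.

\subsection{Case I: the hard wall}
Here $\Lambda:=\mu\ell\to\infty$, and $\mu\theta^2=1/(2\Lambda)$. Let
$\delta=\Lambda^{-1/2}$. Let $-\alpha_1$ be the first zero of $\Ai$, and let
$\Omega$ be a small disc centered at $\lambda_1=\alpha_1e^{-2i\pi/3}$. We define
\[
 \K=\Big\{W\text{ admissible};\ \delta\int_{-\delta}^0W\,d\xi=1\Big\},\qquad
 \T(W,\lambda)=\frac{\W}{N},\quad N=\delta\int_{-\delta}^0\W\,d\xi .
\]

\begin{lemma}
The map $\T$ takes its values in $\K$.
\end{lemma}

\begin{proof}
Let $s_0=-\ell\delta/2$ and $m=|P_-(s_0)|$. On $\{-\delta\le\xi\le0\}$, the
coefficient of \eqref{eq:lin} has $L^1(d\xi)$ norm at most $2/\delta$. On
$\{-\delta\le\xi\le-\delta/2\}$, we have $|P_-|\le m$, so $\partial_\xi P_-$ has
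mean at most $4m/\delta$ and oscillation at most $2m/\delta$. Gronwall's lemma
for $|P_-|+\delta|\partial_\xi P_-|$ then gives $\delta\le Cm$, because $v_-$ is
a unit vector.

Let $B=e^{-\mu s_0}=e^{\sqrt\Lambda/2}$, and let $\bar G$ be the mean of
$\kappa*g$ on $I=[s_0,s_0+1/\mu]$. Since $|P_-|$ is nondecreasing,
$g\ge c\delta^2B$ on $[s_0,s_0+2/\mu]$. The length of $I$ in the variable $\xi$
is $\delta^2$. Therefore
\[
 \bar G\ge c\delta^2B\kappa_0,\qquad N\ge c\delta^3B\bar G,\qquad
 \text{and so } N\ge\kappa_0 .
\]

Now let $s\ge0$. Since $\kappa$ is decreasing, the contribution of
$(-\infty,s_0]$ to $\kappa*g_0(s)$ is at most $\bar G$. On $[s_0,s_1]$, we have
$g(s')\le CBe^{-0.9\mu(s'-s_0)}$ by \eqref{eq:left} and \eqref{eq:mid}. The
integral of $\kappa$ on any interval of length $1/\mu$ is at most $2\kappa_0$, so
the contribution of $[s_0,s_1]$ is at most $CB\kappa_0\le C\delta^{-2}\bar G$.
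Thus
\[
 \W_0(s)/N\le C\delta^{-5}B^{-1}e^{-\mu s}\le e^{-\mu s},\qquad s\ge0 .
\]
Lemma~\ref{lem:new} now shows that $\W/N\le2e^{-\mu s}$ on $[0,s_1]$, and that
$|\W|/N\le(2^\g+1)e^{-\mu s_1}\le e^{-\mu s_1/4}$ in $\Sigma$.
\end{proof}

We take
$f=\left(P_+/\partial_\xi P_+-P_-/\partial_\xi P_-\right)_{|s=0}$. For
$-\delta\le\xi\le0$, we have
$|P_-(0)|^2\le2|P_-|^2+2\delta\int_{-\delta}^0|\partial_\xi P_-|^2d\xi$. Averaging
against $\delta W\,d\xi$ and using \eqref{eq:green}, we find
\[
 |P_-(0)|^2\le2\delta\Re\left(\overline{P_-}\partial_\xi P_-\right)(0).
\]
So the second term of $f$ is at most $2\delta$ in modulus.

For the first term, apply \eqref{eq:det} with $\widetilde W=0$:
\[
 |\det(v_+,\widetilde v_+)|\le C\int_0^\infty e^{-\Lambda\xi/4+\Lambda\xi/10}d\xi
 +e^{-\mu s_1/4+o(\mu s_1)}\longrightarrow0 .
\]
Up to a subsequence, $\widetilde P_+$ converges locally uniformly to a nonzero
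solution of $\Psi''=-(\xi+\lambda)\Psi$. By Lemma~\ref{lem:ray} with $\xi_0=0$,
\eqref{eq:flux} at $t=t_0$, and Fatou's lemma, $\Psi$ is square integrable on
$e^{i\pi/8}\R_+$. It is therefore a multiple of
$\Ai(e^{-i\pi/3}(\xi+\lambda))$. Hence
\[
 f\longrightarrow f_0(\lambda)=e^{i\pi/3}\frac{\Ai}{\Ai'}\left(e^{-i\pi/3}\lambda\right),
\]
which has a simple zero at $\lambda_1$. Lemma~\ref{lem:fixed} applies.

\subsection{The invariant set in cases II and III}
Now $\g\le Cn^{2/3}$ and $\mu s=\xi$. Let $\eta=\sqrt\theta=\sqrt\nu/\mu$. We have
\begin{equation}\label{eq:sizes}
 cn^{-1/6}\le\eta\to0,\qquad\nu\eta/\mu\to\infty,\qquad\mu s_1=o(n),\qquad
 1/\eps\le Cn^{1/4}.
\end{equation}
Let $\K$ be the set of pairs $(W,W^\flat)$ of admissible potentials such that
$W^\flat$ is holomorphic in $\mathcal S$, and
\begin{gather}
 |W-W^\flat|\le e^{-c_0n}\ \text{ on }\R\cup\Sigma,\qquad
 |W^\flat|\le3c_*\ \text{ on }\mathcal C,\label{eq:K1}\\
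 |W^\flat-c_*e^{-\xi}|\le\sqrt\eta\quad\text{for }\xi\in\C,\ |\xi|\le\tfrac14|\log\eta| .\label{eq:K2}
\end{gather}
Here $c_0>0$ is a small absolute constant. We define
$\T=c_*\W(0)^{-1}(\W,\W^\flat)$, where the density $g$ is computed from
$(W,\lambda)$.

\begin{lemma}
For every admissible $W$ and every $\lambda\in\Omega$, $\T$ belongs to $\K$. In
particular, $\K$ is not empty.
\end{lemma}

\begin{proof}
From \eqref{eq:left}, \eqref{eq:mid} and \eqref{eq:sizes}, we infer
\begin{equation}\label{eq:tails}
 g\le e^{-2\mu|s|}\ \text{ for }s\le-\eta,\qquad
 g\le e^{-\mu s/2}\ \text{ for }\eta\le s\le s_1,
\end{equation}
and $g\le e^{C\mu\eta}$ for $|s|\le\eta$. The coefficient of \eqref{eq:lin} is
bounded for $0\le\xi\le1$, and $v_+$ is a unit vector. Hence
$\int_0^1|P_+|^2d\xi\ge c\eps$, and by Lemma~\ref{lem:kernel}(3)--(4),
\[
 \W(0)\ge n^{-C}\kappa(0)\ge n^{-C}\kappa_0 .
\]
By \eqref{eq:tails}, the mass of $g_0$ outside $[-\eta,\eta]$ is at most
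$Ce^{-\sqrt\nu/2}$. So this part of $g_0$ contributes $O(\eta)\W(0)$ to
$\kappa*g$ on $\R$. Also, $\W_\infty\le e^{-0.9\mu s_1}\W(0)$ on $\R$, by
Lemma~\ref{lem:new}. Therefore
\[
 \W(0)=(1+O(\eta))\int_{-\eta}^\eta\kappa^\flat g .
\]
For $|\xi|\le\frac14|\log\eta|$, Lemma~\ref{lem:kernel}(3) gives in the same way
\[
 e^\xi\,\W^\flat/\W(0)=1+O(\eta\log^2\eta).
\]
This implies \eqref{eq:K2}.

If $s\ge0$ and $|s'|\le\eta$, then
$\kappa^\flat(s-s')\le e^{C\g\eta s}\kappa^\flat(s')$. This follows from
Lemma~\ref{lem:kernel}(3) if $s\le2\eta$, and from monotonicity otherwise. Thus,
for $s\ge0$,
\[
 \W_0(s)\le2e^{-0.9\mu s}\W(0),\qquad \W(s)\le3e^{-0.9\mu\min(s,s_1)}\W(0).
\]
In view of Lemma~\ref{lem:new}, the first component of $\T$ is admissible. Since
$|\W^\flat(s)|\le e^{\g(\Im s)^2}\W(\Re s)$, so is the second one, and it is
bounded by $3c_*$ on $\mathcal C$.

Finally, Lemma~\ref{lem:kernel}(1) gives
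$\W_0\le2^\g\kappa(0)\int e^{-\mu s}g_0\le C^\g\W(0)$ on $\R$. The first bound in
\eqref{eq:K1} then follows from Lemmas~\ref{lem:kernel}(4) and \ref{lem:new},
because $\g=o(n)$.
\end{proof}

For $(W,W^\flat)\in\K$, let $P_\pm^\flat$ and $v_\pm^\flat$ be associated with
$W^\flat$. By Lemmas~\ref{lem:left} and \ref{lem:right}, \eqref{eq:sizes} and
\eqref{eq:K1},
\begin{equation}\label{eq:close}
 |\det(v_\pm,v_\pm^\flat)|\le e^{-c_0n/2}.
\end{equation}

\subsection{Case II: the exponential wall}
The limit equation is
\begin{equation}\label{eq:model}
 h_\infty^2\Psi''=\left(c_*e^{-\xi}-\xi-\lambda\right)\Psi .
\end{equation}

\begin{lemma}\label{lem:model}
Up to constant factors, \eqref{eq:model} has a unique solution $\Psi_-$ which is
bounded on $\R_-$, and a unique solution $\Psi_+$ which is square integrable on
$e^{i\pi/8}\R_+$. They can be chosen entire in $\lambda$. For a suitable
$c_*>0$, their Wronskian $\mathcal D(\lambda)$ has an isolated zero $\lambda_0$,
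with $\Re\lambda_0=-1$ and $\Im\lambda_0<0$.
\end{lemma}

\begin{proof}
Translating $\xi$ by $b\in\R$ changes $(c_*,\lambda)$ into
$(e^{-b}c_*,\lambda+b)$. So we may take $c_*=1$ and forget the condition on
$\Re\lambda_0$. With $X=\xi+\lambda$, let
\[
 \Phi_+=\Ai\big(h_\infty^{-2/3}e^{-i\pi/3}X\big),\qquad
 \Phi_-=K_0\big(2e^{-\xi/2}/h_\infty\big).
\]
These functions solve \eqref{eq:model} with the term $e^{-\xi}$, respectively
$-\xi-\lambda$, removed. We put this term back through the Volterra equation for
$\Psi_\pm/\Phi_\pm$, whose kernel is
$h_\infty^{-2}\int_\xi^{\xi'}\Phi_\pm(\xi')^2\Phi_\pm(y)^{-2}dy$.

For $\Psi_+$, we work in the sector $0\le\arg X\le\pi/4$, and integrate along
half-lines of direction $e^{i\pi/8}$. By the asymptotics of $\Ai$, the kernel is
bounded. For $\Psi_-$, we integrate from $-\infty$, and the kernel is
$O(e^{\xi'/2})$. We obtain solutions which are entire in $\lambda$, with
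\[
 \Psi_+/\Phi_+=1+O(|e^{\lambda-X}|),\qquad
 \Psi_-/\Phi_-=1+O\big((1+|\xi|+|\lambda|)e^{\xi/2}\big),
\]
wherever these errors are bounded. The same estimates hold for the derivatives
of the quotients. Uniqueness follows, since $\Psi_\pm\int\Psi_\pm^{-2}$ grows.

Apply these estimates at $X=2(1+|\lambda|)$ and at $\xi=-2\log(2+|\lambda|)$
respectively, and then use Gronwall's lemma up to $\xi=0$. We find
$|\mathcal D(\lambda)|\le C\exp(C|\lambda|^{3/2})$.

Now let $\lambda\to-\infty$ in $\R$. The coefficient of \eqref{eq:model} is
positive for $\xi\le|\lambda|$. There $\Psi_-$ is positive and increasing, and
$\Psi_-(0)\ge\Phi_-(0)$. The coefficient exceeds $|\lambda|/2$ on
$[0,|\lambda|/2]$, so $\Psi_-(|\lambda|)\ge c\exp(c|\lambda|^{3/2})$. At the point
$\xi=|\lambda|$, that is $X=0$, $\Psi_+$ tends to $\Ai(0)$ and $\Psi_+'/\Psi_+$
has a nonreal limit, whereas $\Psi_-'/\Psi_-$ is real. Hence
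$|\mathcal D(\lambda)|\ge c\exp(c|\lambda|^{3/2})$.

By Hadamard's theorem, an entire function of order less than $2$ without zeros
is the exponential of an affine function. So $\mathcal D$ has a zero
$\lambda_0$, which is isolated. If $\Im\lambda_0\ge0$, then
$\Im(\overline{\Psi_-}\Psi_-')$ is nonincreasing on $\R$, and vanishes at
$-\infty$. This is impossible, since
$\Im(\Psi_+'/\Psi_+)\sim\sqrt\xi/h_\infty$ at $+\infty$.
\end{proof}

Choose a linear form $l$ on $\C^2$ which does not vanish on
$(\Psi_\pm,h_\infty\Psi_\pm')(0)$ at $\lambda=\lambda_0$. Let $\Omega$ be a small
disc centered at $\lambda_0$, and set
\[
 f=\frac{\det(v_+,v_-)}{l(v_+)\,l(v_-)} .
\]
By \eqref{eq:K2}, $P_\pm^\flat$ converge locally uniformly, up to a subsequence,
to nonzero solutions of \eqref{eq:model}. The limit of $P_-^\flat$ is bounded on
$\R_-$, by \eqref{eq:left}. The limit of $P_+^\flat$ is square integrable on
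$e^{i\pi/8}\R_+$, by Lemma~\ref{lem:ray}. In view of \eqref{eq:close}, $f$
converges to the product of $\mathcal D$ with a nonvanishing holomorphic
function. Lemma~\ref{lem:fixed} applies.

\subsection{Case III: the complex barrier top}
Now $\eps\to0$. Let $\Omega$ be the disc of radius $1/2$ centered at
$\lambda_*=-1-i\pi$. The equation for $P^\flat_\pm$ has the coefficient
$e^{2s}(\mathcal V-\lambda)$, where $\mathcal V=e^{-2s}(W^\flat-F)$. By
\eqref{eq:K2}, locally uniformly in $\C$,
\[
 \mathcal V\longrightarrow e^{-\xi}-\xi=\lambda_*-H(\xi-i\pi),\qquad H(y)=e^{-y}+y-1 .
\]
So $\mathcal V$ has a unique critical point $\xi_*$ near $i\pi$. The critical
value depends on $\lambda$ only through $a^2/\nu^2$, hence with a Lipschitz
constant $O(\theta^2)$. Let $D$ be a small disc centered at
$\chi_0=-i/\sqrt2$. For $\chi\in\overline D$, the equation
\[
 \lambda=\mathcal V(\xi_*)+\eps\chi
\]
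has a unique solution $\lambda\in\Omega$, which is continuous in
$(W^\flat,\chi)$. We use $\chi$ as the parameter in Lemma~\ref{lem:fixed}. At the
point $\xi=\xi_*+y$, uniformly for bounded $y$, the coefficient is
\begin{equation}\label{eq:coef}
 \mathsf q(y)=-H(y)+o(1)|y|^2-\eps\chi(1+o(1)).
\end{equation}
Set $y=\sqrt\eps X$, and rescale $P_\pm^\flat$ so that $(P,P_X)$ is a unit vector
at $X=0$. Up to a subsequence, these functions converge locally uniformly to
nonzero solutions $\Psi_\pm$ of
\begin{equation}\label{eq:weber}
 \Psi''=-\left(X^2/2+\chi\right)\Psi .
\end{equation}

\begin{lemma}
The function $\Psi_+$ is square integrable on $e^{i\pi/8}\R_+$, and $\Psi_-$ is
square integrable on $-e^{i\pi/4}\R_+$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ray} with $\xi_0=\xi_*$. For $t\le t_0$, \eqref{eq:coef}
gives
\[
 \eps^2A=e^{i\pi/4}H(te^{i\pi/8})+o(1)t^2+O(\eps).
\]
The derivative of the first term is $e^{3i\pi/8}(1-e^{-y})$, with
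$y=te^{i\pi/8}$. Its imaginary part is positive for $t>0$. Indeed,
$0\le\arg(1-e^{-y})<\pi/2$ if $\Im y\le\pi$, and $|e^{-y}|\le e^{-\pi}$
otherwise. It is also equivalent to $t$ near $0$. Hence
$\eps^2\Im A\ge ct^2-C\eps$ on $[0,t_0]$, and $\Im A\ge0$ for $t\ge t_0$. Write
\eqref{eq:flux} at $t=C_1\sqrt\eps$, with $C_1$ large. In the variable $X$, its
left hand side is bounded. Fatou's lemma gives the first claim.

For $P=P_-^\flat$, we follow the segment $y=-te^{i\pi/4}$,
$0\le t\le t_*=\sqrt2\Im\xi_*$. It ends on the negative real axis of the $\xi$
plane, and $t_*\to\pi\sqrt2$. Along it,
\begin{equation}\label{eq:seg}
 (\overline PP_\xi)(t)=(\overline PP_\xi)(t_*)+\int_t^{t_*}
 \left(e^{-i\pi/4}|P_t|^2+e^{i\pi/4}\eps^{-2}\mathsf q|P|^2\right).
\end{equation}
By Taylor's formula,
\[
 -H(-te^{i\pi/4})=-it^2\int_0^1(1-b)\exp\left(bte^{i\pi/4}\right)db .
\]
The integral equals $1/2$ for $t=0$, and has a positive imaginary part for
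$0<t\le\pi\sqrt2$. So $-t^{-2}H(-te^{i\pi/4})$ stays in a compact subset of
$\{-\pi/2\le\arg<\pi/2\}\setminus\{0\}$. By \eqref{eq:coef}, there is a fixed
$\vartheta\in(0,\pi/4)$ such that
$\Re(e^{i\vartheta}\mathsf q)\ge ct^2-C\eps$ on $[0,t_*]$.

Multiply \eqref{eq:seg} by $e^{i(\vartheta-\pi/4)}$, and take the real part. The
term in $|P_t|^2$ is nonnegative. So is the boundary term at $t_*$, by
Lemma~\ref{lem:left}. Taking $t=C_1\sqrt\eps$, we conclude as before.
\end{proof}

Let $U$ be the parabolic cylinder function \cite[\S12.2]{DLMF}, and set
$b=-i\chi/\sqrt2$. Up to a factor, the only solution to \eqref{eq:weber} which
decays on a ray of the sector $0<\arg X<\pi/2$ is
$\Psi(X)=U(b,2^{1/4}e^{-i\pi/4}X)$. So $\Psi_\pm$ is a multiple of $\Psi(\pm X)$.

Consider the two solutions to the equation with potential $W^\flat$ whose
Cauchy data at $s=0$ are $v_+$ and $v_-$. Let $f$ be the difference of their
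logarithmic derivatives $P_X/P$ at $\xi_*$. The transfer matrix from $0$ to
$\xi_*$ and its inverse have norm at most $e^{C/\eps}\le e^{Cn^{1/4}}$. By
\eqref{eq:close}, we may therefore replace $v_\pm$ with $v_\pm^\flat$ in the limit:
\[
 f\longrightarrow f_0(\chi)=\frac{2\Psi'(0)}{\Psi(0)}
 =-2^{7/4}e^{-i\pi/4}\,\frac{\Gamma(3/4+b/2)}{\Gamma(1/4+b/2)} .
\]
This function has a simple zero at $b=-1/2$, that is, at $\chi_0$.
Lemma~\ref{lem:fixed} applies.

\subsection{Completion of the proof of Theorem~\ref{thm:profile}}
In all cases, we have found $(W,\lambda)$ such that $W$ is a positive multiple
of $\W$, and the unit vectors $v_\pm$ are proportional. The latter means that
$P_+$ and $P_-$ differ by a factor of modulus one, so $g=e^{-\mu s}|P_+|^2$ on
$\R$. A suitable multiple of $P_+$ then solves \eqref{eq:P}.

The function $Q$ given by \eqref{eq:QP} is bounded, and solves
\eqref{eq:profile} away from the origin, with a continuous potential. The
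singularity at the origin is removable. Locally, the potential is at least as
smooth as $|Q|^2$, so $Q\in C^\infty$ by elliptic regularity.

By \eqref{eq:far}, $|Q|\asymp r^{\mu-\nu}=r^{-\sigma}$ at infinity. Moreover,
$\partial_s\log Q=izp-\nu$ is bounded and holomorphic in $\Sigma$. Cauchy's
estimates give $|\partial_s^jQ|\lesssim|Q|$ for large real $s$ and all $j$. So
$Q$ has all the announced properties. This contradicts the choice of the
sequence in \S\ref{sec:strategy}, and proves the theorem.

\section{Localization: proof of Theorem~\ref{thm:blowup}}\label{sec:local}

From now on, $(n,\g)$ is fixed. Set $L=e^{-a\tau}=\sqrt{1-2at}$ and
$u(t,x)=L^{-\sigma+i\omega/a}w(\tau,x/L)$. Then \eqref{eq:H} becomes
\begin{equation}\label{eq:w}
 \partial_\tau w=\mathcal Lw-i\left(|y|^{-\g}*|w|^2\right)w,\qquad
 \mathcal L=i\Delta+i\omega-a(\sigma+y\cdot\nabla),
\end{equation}
and $Q$ is a stationary solution. Let $m=s_c+1/2$. We work in the real Hilbert
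space $\HH$ of radial functions in $\dot H^m\cap\dot H^n$, with
$\|w\|_\HH^2=\|w\|_{\dot H^m}^2+\|\nabla^nw\|_{L^2}^2$. Since $m<n/2$, it embeds
into $L^\infty$, and $C_0^\infty$ is dense in it. A dyadic decomposition and the
bounds of Theorem~\ref{thm:profile} show that $Q\in\HH$.

The operator $e^{\tau\mathcal L}$ is the composition of a free Schr\"odinger
evolution with a dilation, and it multiplies the $\dot H^j$ norm by
$e^{-a(j-s_c)\tau}$. So $\|e^{\tau\mathcal L}\|_{\HH\to\HH}\le e^{-a\tau/2}$.

We recall the product rules \cite[Ch.~2]{BCD}:
$\dot H^j\cdot\dot H^k\subset\dot H^{j+k-n/2}$ if $j,k<n/2$ and $j+k>0$, and
\[
 \|w_1w_2\|_{\dot H^j}\lesssim\|w_1\|_{L^\infty}\|w_2\|_{\dot H^j}
 +\|w_1\|_{\dot H^j}\|w_2\|_{L^\infty},\qquad j>0.
\]
Convolution with $|y|^{-\g}$ gains $n-\g$ derivatives. With
$\mathcal Y=\dot H^{n/2-1/4}\cap\dot H^n$, and since $m+1/4<n/2$, we obtain
\begin{equation}\label{eq:prod}
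 \left\||y|^{-\g}*(w_1w_2)\right\|_{\dot H^{n/2-1}\cap\dot H^{2n-\g}}
 \lesssim\|w_1\|_\HH\|w_2\|_\HH,\qquad
 \|Vw\|_\HH\lesssim\|V\|_{\mathcal Y}\|w\|_\HH .
\end{equation}
The nonlinearity is thus a continuous cubic map on $\HH$. The flow of
\eqref{eq:w} at time $1$ is defined and smooth near $Q$. We write it as
$Q+v\mapsto Q+Sv+\mathcal N(v)$, with $\mathcal N(0)=0$ and $D\mathcal N(0)=0$.
Here $S=e^{\mathcal L+\mathcal B}$, where
\[
 \mathcal Bv=-iVv-2i\left(|y|^{-\g}*\Re(\overline Qv)\right)Q,\qquad
 V=|y|^{-\g}*|Q|^2\in\mathcal Y .
\]

\begin{lemma}
The essential spectral radius of $S$ is at most $e^{-a/2}$.
\end{lemma}

\begin{proof}
We first show that the symmetric part $\mathcal B_s$ of $\mathcal B$ is compact.
By \eqref{eq:prod} and density, we may assume that $V,Q\in C_0^\infty$, with $V$
real. The second term of $\mathcal B$ then maps $\HH$ into functions of
$H^{2n-\g}$ with a fixed compact support. It is compact, since $\g<n$. For the
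first term,
\[
 \Re\langle iVv,v\rangle_\HH=\Re\langle iVv,v\rangle_{\dot H^m}
 +\Re\langle i[\nabla^n,V]v,\nabla^nv\rangle_{L^2}.
\]
The maps $V:\HH\to\dot H^m$ and $[\nabla^n,V]:\HH\to L^2$ are compact by
Rellich's theorem, and the claim follows.

The operator $\mathcal B-\mathcal B_s$ is bounded and skew-adjoint, so
$\|e^{\mathcal L+\mathcal B-\mathcal B_s}\|\le e^{-a/2}$. By Duhamel's formula, $S$
differs from $e^{\mathcal L+\mathcal B-\mathcal B_s}$ by a compact operator.
\end{proof}

Choose $\rho\in(e^{-a/2},1)$ such that the complexification of $S$ has no
spectrum on the circle of radius $\rho$. Let $\Pi_s$ and $\Pi_u$ be the spectral
projectors for the inside and the outside of this circle. Then $\Pi_u$ has
finite rank. For small $v^s\in\Pi_s\HH$, the system
\[
 v_j=S^jv^s+\sum_{0\le k<j}S^{j-1-k}\Pi_s\mathcal N(v_k)
 -\sum_{k\ge j}S^{j-1-k}\Pi_u\mathcal N(v_k),\qquad j\ge0,
\]
has a unique small solution for the norm $\sup_j\rho^{-j}\|v_j\|_\HH$, by
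contraction. The sequence $Q+v_j$ is an orbit of the flow at time $1$. We have
$v_0=v^s+\Theta(v^s)$, where $\Theta$ takes its values in $\Pi_u\HH$ and
$\Theta(0)=0$. The Lipschitz constant of $\Theta$ on a ball centered at $0$ goes
to zero with the radius.

By density, there is a finite dimensional space $Z\subset C_0^\infty\cap\HH$ such
that $\Pi_u:Z\to\Pi_u\HH$ is an isomorphism. Take $Q_1\in C_0^\infty\cap\HH$ close
enough to $Q$. The equation
\[
 \Pi_u(Q_1-Q+\phi)=\Theta\big(\Pi_s(Q_1-Q+\phi)\big)
\]
has a small solution $\phi\in Z$, again by contraction. The solution to
\eqref{eq:w} with datum $u_0=Q_1+\phi\in C_0^\infty$ is therefore global, and
$\|w(\tau)-Q\|_\HH\le C\rho^\tau$. This is \eqref{eq:conv}, with $T=1/(2a)$ and
$\kappa_*=|\log\rho|/a$.

The corresponding solution $u$ belongs to $C([0,T);\HH)$, and it is unique in
this class by \eqref{eq:prod}. For $j\ge n$, the product rules give
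\[
 \left\|\left(|x|^{-\g}*|u|^2\right)u\right\|_{H^j}\lesssim\|u\|_\HH^2\|u\|_{H^j}.
\]
So the local $H^j$ solution coincides with $u$, and extends to $[0,T)$ by
Gronwall's lemma. The proof of Theorem~\ref{thm:blowup} is complete.

\section{Proof of Corollary~\ref{cor:crit}}\label{sec:cor}

We have $\dot H^{s_c}\subset L^{n/\sigma}$, and the latter norm is invariant under
the scaling. Let $\varrho=L^{-\kappa_*/\sigma}$. By \eqref{eq:conv} and the lower
bound on $|Q|$,
\[
 \|u(t)\|_{L^{n/\sigma}}\ge\|Q\|_{L^{n/\sigma}(|y|\le\varrho)}-C\varrho^\sigma L^{\kappa_*}
 \ge c(\log\varrho)^{\sigma/n}-C .
\]
This is the first claim. For the second one, replace $u$ with
$b^\sigma u(b^2t,bx)$. The blow-up time is multiplied by $b^{-2}$, the $\dot H^s$
norm of the datum by $b^{s-s_c}$, and the energy by $b^{4-\g}$. Since $\g>4$, it
suffices to let $b\to\infty$.

\end{document}
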